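\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathrm F}
\newcommand{\Ms}{M^\star}
\newcommand{\Us}{U^\star}
\newcommand{\Vs}{V^\star}
\newcommand{\cP}{\mathcal P}
\newcommand{\PO}{\mathcal P_\Omega}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\Trim}{\mathsf{Trim}}
\DeclareMathOperator{\tr}{tr}

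\title{\bf Heavy-tailed Matrix Completion at the Optimal Sample Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the estimation of an $n\times n$ matrix of rank $r$ and incoherence $\mu$ whose entries are revealed with probability $p$, after the addition of independent centered noise of variance at most $\sigma^2$. No higher moment and no symmetry is assumed. We give a polynomial-time projected gradient method that converges geometrically to Frobenius error $O(\sigma\sqrt{nr/p})$ once the expected sample size exceeds a constant multiple of $\mu rn\log n$. Both the error and the sample size are optimal up to absolute constants. Neither depends on the condition number $\kappa$, and the noise level may be arbitrary and unknown. The earlier guarantee of Wang and Fan needs $\kappa^6\mu^2r^4n\log^2n$ samples and a lower bound on the signal-to-noise ratio. Our method also tolerates an order-optimal number of adversarial outliers in every row and column. The proof rests on a uniform restricted isometry property of entrywise sampling that costs a single logarithm, and on a logarithm-free norm bound for adaptively trimmed heavy-tailed matrices.
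\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Ratings tables, panels of asset returns and gene expression arrays are often close to low rank, incompletely recorded, and subject to occasional very large errors. A basic model for such data is \emph{matrix completion with heavy-tailed noise}. An unknown matrix $\Ms\in\R^{n\times n}$ of rank $r$ is to be estimated from
\begin{equation}\label{eq:model}
M_{ij}=\Ms_{ij}+\varepsilon_{ij},\qquad (i,j)\in\Omega,
\end{equation}
where $\Omega$ contains each position with probability $p$, and the noise is known only to have mean zero and variance at most $\sigma^2$.

Two limits apply to every method. If $\Ms$ has incoherence $\mu$, then order $\mu rn\log n$ observations are needed even without noise \citep{CT10}. With Gaussian noise, a Frobenius error of order $\sigma\sqrt{nr/p}$ cannot be avoided \citep{KLT11,NW12}. We ask whether a single efficient estimator reaches both limits.

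\subsection{Comparison with prior theory}

\paragraph{Limitations of prior works.}
Robust convex estimators need only a second moment \citep{Min18,YSZ24}. Their error bounds, however, scale with $\sigma+\|\Ms\|_\infty$, so they do not vanish with the noise. \citet{WF22} obtained an error proportional to $\sigma$ by running gradient descent on a factorized Huber loss. Write $\sigma_{\min}$ for the least nonzero singular value of $\Ms$ and $\kappa$ for its condition number. Their general theorem assumes
\begin{equation}\label{eq:WF}
n^2p\gtrsim\kappa^6\mu^2r^4n\log^2n
\qquad\text{and}\qquad
\sigma\sqrt{\frac np}\lesssim\frac{\sigma_{\min}}{\kappa^2\sqrt\mu\,r\log n},
\end{equation}
and they pose the improvement of the dependence on $r$ and $\kappa$ as an open problem. Restrictions of this type appear for sub-Gaussian noise as well \citep{CCFMY20}. The sample size $\mu rn\log n$ was reached only recently, for noiseless observations \citep{Har26,Yan26}. This leaves three questions.
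\begin{enumerate}
\item \emph{Does the noiseless sample size suffice for optimal estimation under heavy-tailed noise?}
\item \emph{Can all conditions on the singular values of $\Ms$ be dropped?}
\item \emph{Can this be done in polynomial time, without knowing $\sigma$?}
\end{enumerate}

\paragraph{Our contribution.}
We answer all three questions affirmatively; see Table~\ref{tab}. Our algorithm differs from that of \citet{WF22}. It needs logarithmically many iterations, whatever the condition number, but each iteration solves a semidefinite program and so costs more than a factorized gradient step.

\begin{table}[ht]
\centering\small
\caption{Guarantees for the Frobenius error, up to absolute constants. A signal condition is a lower bound on $\sigma_{\min}/\sigma$. The errors in the first two rows are those implied by the published bounds.}\label{tab}
\medskip
\begin{tabular}{lcccc}
\toprule
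& Noise & Lower bound on $np$ & Signal condition & Error\\
\midrule
\citet{CCFMY20} & sub-Gaussian & $\kappa^4\mu^2r^2\log^3n$ & yes & $\kappa^2\sigma\sqrt{nr/p}$\\
\citet{WF22} & finite variance & $\kappa^6\mu^2r^4\log^2n$ & yes & $\kappa\sigma\sqrt{nr/p}$\\
\citet{CLY26} & none & $\mu r\log n\log(2\mu r\kappa)$ & -- & $0$\\
\citet{Har26} & none & $\mu r\log n$ & -- & $0$\\
\citet{Yan26} & none & $\mu r\log n$ & -- & $0$\\
\textbf{This paper} & finite variance & $\mu r\log n$ & no & $\sigma\sqrt{nr/p}$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Paper organization and notation}

Section~\ref{sec:main} states the algorithm, its guarantees and the matching lower bounds. Section~\ref{sec:prior} discusses related work. Section~\ref{sec:proof} derives the theorems from four lemmas, which are proved in the appendices. Section~\ref{sec:disc} lists what remains open.

We write $\|\cdot\|$, $\|\cdot\|_\F$ and $\|\cdot\|_*$ for the spectral, Frobenius and nuclear norms, $\|A\|_\infty$ for the largest absolute entry, and $\|A\|_{2,\infty}$ for the largest Euclidean norm of a row. The $i$th row and $j$th column of $A$ are $A_{i,\cdot}$ and $A_{\cdot,j}$. The map $\cP_S$ sets the entries outside $S$ to zero. A \emph{line} is a row or a column, and its norm is the Euclidean one. A set of positions is \emph{$k$-thin} if it has at most $k$ elements in every line. Throughout, $n\ge2$. The letter $C$ and the symbols $\lesssim$ and $O(\cdot)$ stand for absolute constants that need not be the same at each occurrence.

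\section{Robust matrix completion and main results}\label{sec:main}

\subsection{Model and algorithm}

\paragraph{Model.}
The target $\Ms$ is a fixed matrix of rank $r$, with compact SVD $\Ms=\Us\Sigma^\star V^{\star\top}$.

\begin{assumption}\label{as}
The data follow \eqref{eq:model}, with the following properties.
\begin{enumerate}
\item \textbf{(Sampling)} The events $\{(i,j)\in\Omega\}$ are independent and have probability $p\in(0,1]$.
\item \textbf{(Noise)} The entries of $E=(\varepsilon_{ij})$ are independent of each other and of $\Omega$. They satisfy $\E\varepsilon_{ij}=0$ and $\E\varepsilon_{ij}^2\le\sigma^2$.
\end{enumerate}
\end{assumption}

\paragraph{Algorithm.}
Besides the data, the inputs are $r$, $p$ and an integer outlier budget $s\ge0$. Under Assumption~\ref{as} one takes $s=0$. With small absolute constants $c_0,c_1>0$, fixed in Section~\ref{sec:contraction}, put
\begin{equation}\label{eq:knu}
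k=s+\lceil40\log n\rceil,\qquad \nu=c_0p/k .
\end{equation}
Each iteration has two ingredients.
\begin{itemize}
\item \emph{Trimming.} Let $R$ be a matrix and $\tau\ge0$. Let $\cE$ be the set of positions where $|R_{ij}|$ is among the $2k$ largest values both in its row and in its column, with ties broken in a fixed order. In each line of $\cP_\cE(R)$ separately, mark the fewest largest entries whose removal leaves norm at most $\tau$. Let $\cT\subseteq\cE$ be the set of all marked positions, and define $\Trim_\tau(R)=R-\cP_\cT(R)$. At most $2k$ entries are removed from any line. Thus an estimation error concentrated on one row stays visible after trimming.

\item \emph{Projection.} For a matrix $L$ and $\rho\ge0$, let $\cK(L,\rho)$ be the set of $Z\in\R^{n\times n}$ such that
\begin{equation}\label{eq:K1}
\|Z-L\|_\F\le3\rho,\qquad \|Z-L\|_*\le3\sqrt{2r}\,\rho,
\end{equation}
and such that, for some $\Gamma_1,\Gamma_2\succeq0$ of trace at most $9\rho^2$,
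\begin{equation}\label{eq:K2}
Z_{i,\cdot}^\top Z_{i,\cdot}\preceq3\nu(L^\top L+\Gamma_1),\qquad
Z_{\cdot,j}Z_{\cdot,j}^\top\preceq3\nu(LL^\top+\Gamma_2)\qquad\text{for all }i,j.
\end{equation}
These constraints are jointly convex in $(Z,\Gamma_1,\Gamma_2)$. Condition \eqref{eq:K2} is a convex relaxation of incoherence near $L$. It treats every singular direction at its own scale, which is why $\kappa$ will not appear.
\end{itemize}

\begin{algo}[Trimmed projected gradient descent]\label{alg}
Set $Z^0=L^0=0$ and $\rho_0=2\|\PO(M)\|_\F/p$. For $t=0,1,2,\dots$, put
\[
\rho_t=2^{-t}\rho_0,\qquad \tau_t=\frac{c_1p\rho_t}{\sqrt{(1+s)r}},\qquad \cK_t=\cK(L^t,\rho_t),
\]
and perform the following steps.
\begin{enumerate}
\item Compute $W^t=Z^t+p^{-1}\Trim_{\tau_t}\big(\PO(M-Z^t)\big)$.
\item Choose any $Z^{t+1}\in\cK_t$ with
\begin{equation}\label{eq:proj}
\|Z^{t+1}-W^t\|_\F^2\le\min_{Z\in\cK_t}\|Z-W^t\|_\F^2+\rho_t^2/8 .
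\end{equation}
If $\cK_t$ is empty, set $Z^{t+1}=L^t$.
\item Let $L^{t+1}$ be a best approximation of $Z^{t+1}$ of rank at most $r$ in Frobenius norm.
\end{enumerate}
\end{algo}

The same sample is used in every iteration. Appendix~\ref{app:cost} gives a polynomial-time implementation.

\subsection{Theoretical guarantees}

\begin{definition}[Incoherence]
The matrix $\Ms$ is $\mu$-incoherent if $\|\Us\|_{2,\infty}^2\le\mu r/n$ and $\|\Vs\|_{2,\infty}^2\le\mu r/n$. Necessarily $\mu\ge1$.
\end{definition}

\begin{theorem}\label{thm:main}
There are absolute constants $C_0,C_1$ with the following property. Let $\Ms$ have rank $r$ and be $\mu$-incoherent, let Assumption~\ref{as} hold, and suppose that
\begin{equation}\label{eq:sample}
n^2p\ge C_0\,\mu rn\log n .
\end{equation}
Then, with probability $1-O(n^{-10})$, the iterates of Algorithm~\ref{alg} with $s=0$ satisfy
\begin{equation}\label{eq:main}
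\|L^t-\Ms\|_\F\le2^{1-t}\rho_0+C_1\,\sigma\sqrt{\frac{nr}{p}}\qquad\text{for all }t\ge0 .
\end{equation}
\end{theorem}

Neither the sample size nor the limiting error can be improved by more than a constant factor. The following proposition records the standard lower bounds for exactly our class of matrices.

\begin{proposition}\label{prop:lower}
Let $2\le\mu\le n/r$ and let $\widehat M$ be any estimator. The suprema below are over all $\mu$-incoherent $\Ms$ of rank $r$.
\begin{enumerate}
\item[(a)] With i.i.d.\ $N(0,\sigma^2)$ noise, $\sup\Prob\{\|\widehat M-\Ms\|_\F\ge\frac16\sigma\sqrt{nr/p}\}\ge\frac17$.
\item[(b)] If $p\le\frac14\min\{1,\mu r\log n/n\}$, then even without noise, $\sup\Prob\{\|\widehat M-\Ms\|_\F\ge K\}\ge\frac14$ for every $K>0$.
\end{enumerate}
\end{proposition}

\citet{WF22} state their result for balanced factors. Given a rank-$r$ SVD $L^t=U\Sigma V^\top$, let $F^t\in\R^{2n\times r}$ stack $U\Sigma^{1/2}$ on top of $V\Sigma^{1/2}$. Define $F^\star$ from $\Ms$ in the same way.

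\begin{corollary}\label{cor}
On the event of Theorem~\ref{thm:main}, for all $t\ge0$,
\[
\min_{H^\top H=I_r}\|F^tH-F^\star\|_\F\le\frac{2^{2-t}\rho_0}{\sqrt{\sigma_{\min}}}+2C_1\frac{\sigma}{\sigma_{\min}}\sqrt{\frac np}\,\sqrt{r\sigma_{\min}} .
\]
\end{corollary}

Their limiting error has $\|F^\star\|_\F$ in place of $\sqrt{r\sigma_{\min}}$. Since $2r\sigma_{\min}\le\|F^\star\|_\F^2\le2\kappa r\sigma_{\min}$, ours is never of larger order, and it can be smaller by a factor of order $\sqrt\kappa$. We note three further consequences.

\begin{itemize}
\item \textbf{Every noise level.} Some or all of the singular values of $\Ms$ may lie below the noise level $\sigma\sqrt{n/p}$. At the other extreme, $\sigma=0$ gives $L^t\to\Ms$. The algorithm uses none of $\sigma$, $\mu$, $\kappa$ and $\|\Ms\|_\infty$, and it need not be stopped early.

\item \textbf{Few iterations.} By Markov's inequality, $\|E\|_\F\le n^6\sigma$ with probability at least $1-n^{-10}$. Then $\rho_0\le2n(\|\Ms\|_\F+n^6\sigma)$. For $\sigma>0$, the second term of \eqref{eq:main} therefore dominates after $O(\log(n+\|\Ms\|_\F/\sigma))$ iterations.

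\item \textbf{Rectangular matrices.} Let $\Ms$ be $n_1\times n_2$ with $n_1\le n_2$, $\|\Us\|_{2,\infty}^2\le\mu r/n_1$ and $\|\Vs\|_{2,\infty}^2\le\mu r/n_2$. Append zero rows and sample them artificially. The resulting square matrix is $(\mu n_2/n_1)$-incoherent. Hence $p\ge C_0\mu r\log n_2/n_1$ gives error $O(\sigma\sqrt{n_2r/p})$.
\end{itemize}

Theorem~\ref{thm:main} is a special case of the next result, which also covers outliers and departures from low rank. Both extensions were raised by \citet{WF22}.

\begin{theorem}\label{thm:general}
Let $\Ms$ have rank $r$ and be $\mu$-incoherent. Weaken Assumption~\ref{as} in two ways.
\begin{enumerate}
\item The mean $B=\E E$ may be nonzero, while still $\E\varepsilon_{ij}^2\le\sigma^2$. Let $\beta^2$ be the sum of the squares of the $r$ largest singular values of $B$.
\item An adversary who sees $\Ms$, $\Omega$ and $E$ may replace $M_{ij}$ by arbitrary values on an $s$-thin set $\mathcal O\subseteq\Omega$.
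\end{enumerate}
Suppose that $np\ge C_0\mu r(s+\log n)$. Then, with probability $1-O(n^{-10})$, Algorithm~\ref{alg} satisfies
\[
\|L^t-\Ms\|_\F\le2^{1-t}\rho_0+C_1\left(\sigma\sqrt{\frac{(1+s)nr}{p}}+\beta\right)\qquad\text{for all }t\ge0 .
\]
\end{theorem}

When $\sigma=0$, this gives exact recovery in the limit from $O(\mu rn\log n)$ samples, with a fraction of order $1/(\mu r)$ of the observations corrupted in every line. No larger order is possible; see the end of Appendix~\ref{app:rest}.

\section{Prior arts}\label{sec:prior}

Exact completion by nuclear norm minimization originates with \citet{CR09}. Under the incoherence condition used here, \citet{DC20} proved that $O(\mu rn\log(2\mu r)\log n)$ samples suffice. \citet{Har26} and \citet{Yan26} removed the factor $\log(2\mu r)$, and the latter name noisy observations as a next step. Among nonconvex methods, \citet{CLY26} obtain a noiseless sample size linear in $\mu r$ with inexpensive iterations. They also show that ordinary spectral initialization can cost a factor $\kappa^2$ in the norm they use. The geometrically decreasing radius in Algorithm~\ref{alg} is in the spirit of their multiscale initialization and of the stagewise projected gradient method of \citet{JN15}.

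For heavy-tailed noise, the closest work is \citet{WF22}, whose model we adopt. The convex methods of \citet{Min18}, \citet{FWZ21} and \citet{YSZ24} assume a bound on the size of the entries rather than incoherence, and that bound enters their error. \citet{LW24} remove a logarithm from such errors under additional conditions, such as symmetric noise, but the factor $\max\{\sigma,\|\Ms\|_\infty\}$ remains. For outliers, \citet{CGJ17} tolerate a fraction of order $1/(\mu r)$ with a sample size quadratic in $\mu r$. The device of discarding only entries that are large in both their row and their column is due to \citet{YPCC16}.

Our sampling lemma combines several known ideas. Uniform bounds over max-norm balls, with additional logarithms, appear in \citet{FS11}. Multiscale approximation in the supremum norm underlies the restricted isometry bounds of \citet{Bou14} and \citet{HR17}. \citet{BIK26} treat sampled Fourier matrices by entropic descent with a common potential, and we likewise charge all scales to one potential. Describing a function by its list of corrections is the sample compression principle of \citet{LW86}. The log-determinant potential comes from online learning \citep{Chr14}. What we add is the error class of Section~\ref{sec:geometry}, its decomposition into rectangles, and the convex constraint that keeps the iterates in it.

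Our noise lemma uses the division into light and heavy pairs of Kahn and Szemer\'edi \citep{FKS89}. It is an analogue, for general entries of finite variance, of the regularization theorems for sparse graphs of \citet{FO05} and \citet{LLV17}. For i.i.d.\ entries, regularization by zeroing a submatrix or a set of lines was studied by \citet{RV18}, \citet{Reb18} and \citet{JSS20}. We need a bound that holds for all admissible trimmings at once, because our trimming depends on the iterate.

\section{Proof outline}\label{sec:proof}

It suffices to prove Theorem~\ref{thm:general}, and we work in its setting. We take $C_0$ large in terms of $c_0$, so that
\begin{equation}\label{eq:nu}
\frac rn\le\frac{\mu r}{n}\le\nu=\frac{c_0p}{k}.
\end{equation}
In particular $k\le c_0n$, and the rows of $\Us$ and $\Vs$ have norm at most $\sqrt\nu$.

\subsection{Local geometry}\label{sec:geometry}

Let $\cD$ be the set of matrices $D$ with $\|D\|_\F\le1$ that can be written as
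\begin{equation}\label{eq:D}
D=\Us A_1^\top+A_2V^{\star\top}+N,\qquad N=P_1Q_1^\top=Q_2P_2^\top,
\end{equation}
where, for $a=1,2$,
\[
\|A_a\|_\F\le1,\qquad\|Q_a\|_\F\le1,\qquad\|P_a\|_{2,\infty}\le\sqrt\nu .
\]
The inner dimensions of the two factorizations of $N$ are arbitrary. The set $\cD$ is deterministic and symmetric. It is also convex: for a combination with weights $\lambda$ and $1-\lambda$, concatenate the factors of $N$ with weights $\sqrt\lambda$ and $\sqrt{1-\lambda}$.

For $D\in\cD$, the Cauchy--Schwarz inequality gives
\[
|D_{ij}|\le\sqrt\nu\,\big(\|(A_1)_{j,\cdot}\|_2+\|(A_2)_{i,\cdot}\|_2+\|(Q_2)_{i,\cdot}\|_2\big).
\]
Consequently,
\begin{equation}\label{eq:thin}
\|D\|_\infty\le3\sqrt\nu,\qquad\|\cP_S(D)\|_\F\le3\sqrt{m\nu}\quad\text{for every $m$-thin set }S .
\end{equation}
The projection step keeps the error in a multiple of $\cD$.

\begin{lemma}[Feasible set]\label{lem:geometry}
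Let $L$ have rank at most $r$, with $\|L-\Ms\|_\F\le2\rho$. Then $\Ms\in\cK(L,\rho)$. Moreover, every $Z\in\cK(L,\rho)$ satisfies
\[
Z-\Ms\in13\rho\,\cD\qquad\text{and}\qquad\|Z-\Ms\|_*\le5\sqrt{2r}\,\rho .
\]
\end{lemma}

\subsection{Uniform sampling}

The next lemma takes the place of a leave-one-out analysis. The factors $P_a$ and $Q_a$ in \eqref{eq:D} may depend on $\Omega$ in any way, yet the sampling rate is the one needed for the fixed tangent space alone.

\begin{lemma}[Restricted isometry]\label{lem:rip}
Let $\eta\in(0,1)$ and $p\ge C\eta^{-4}\nu\log n$. With probability $1-O(n^{-10})$,
\[
\big|\langle p^{-1}\PO(D)-D,\,D'\rangle\big|\le\eta\qquad\text{for all }D,D'\in\cD .
\]
\end{lemma}

\subsection{Trimmed noise}

\begin{lemma}[Regularization]\label{lem:reg}
Let $\Xi\in\R^{n\times n}$ have independent entries with $\E\Xi_{ij}^2\le1/n$. With probability $1-O(n^{-10})$, the following holds for all $m,b\ge1$ and all matrices $\widetilde\Xi$. Suppose that $|\widetilde\Xi_{ij}|\le|\Xi_{ij}|$ for all $i,j$, that $\widetilde\Xi$ differs from $\Xi$ in at most $mn$ entries, and that every line of $\widetilde\Xi$ has norm at most $b$. Then
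\[
\|\widetilde\Xi-\E\Xi\|\le C(\sqrt m+b).
\]
\end{lemma}

Let $\Lambda=\PO(M-\Ms)$ be the observed noise, outliers included. Lemma~\ref{lem:reg} leads to the following description of a trimmed residual.

\begin{lemma}[Trimming]\label{lem:trim}
With probability $1-O(n^{-10})$, the following holds for all $\tau>0$ and $A\in\R^{n\times n}$ that satisfy
\begin{equation}\label{eq:trimhyp}
\tau\ge4\sigma\sqrt{np},\qquad k\|A\|_\F^2\le(1+s)n\tau^2 .
\end{equation}
There is a decomposition $\Trim_\tau(A+\Lambda)=A+\widetilde\Lambda+G$ in which
\[
\|\widetilde\Lambda-pB\|\le C\sqrt{1+s}\,\tau,\qquad\|G\|_\F\le3\|A\|_\F,
\]
and $G$ has $3k$-thin support.
\end{lemma}

\subsection{Contraction}\label{sec:contraction}

Fix $\eta=10^{-5}$. If $c_0$ is small enough, Lemma~\ref{lem:rip} applies by \eqref{eq:nu}. From now on we work on the events of Lemmas~\ref{lem:rip} and~\ref{lem:trim}, and the argument is deterministic. Put
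\[
\rho_\star=C_\star\Big(\sigma\sqrt{(1+s)nr/p}+\beta\Big).
\]

\begin{lemma}[One gradient step]\label{lem:step}
The absolute constants $c_1$, $C_\star$ and $c_0$ can be chosen so that the following holds. Let $\rho>\rho_\star$, and let $Z$ satisfy $\|Z-\Ms\|_\F\le\rho$ and $Z-\Ms\in26\rho\,\cD$. Define
\[
\tau=\frac{c_1p\rho}{\sqrt{(1+s)r}},\qquad W=Z+p^{-1}\Trim_\tau\big(\PO(M-Z)\big).
\]
Then $|\langle W-\Ms,D'\rangle|\le\rho^2/16$ for every $D'\in13\rho\,\cD$ with $\|D'\|_*\le5\sqrt{2r}\,\rho$.
\end{lemma}

\begin{proof}
Let $D=\Ms-Z$ and $A=\PO(D)$, so that $\PO(M-Z)=A+\Lambda$. Lemma~\ref{lem:rip} gives
\[
\|A\|_\F^2\le p(1+26^2\eta)\rho^2\le2p\rho^2 .
\]
The first condition in \eqref{eq:trimhyp} holds if $c_1C_\star\ge4$. The second holds if $2kr/(np)\le c_1^2$, which by \eqref{eq:nu} follows from $2c_0\le c_1^2$. Lemma~\ref{lem:trim} then yields
\[
W-\Ms=\big(p^{-1}\PO(D)-D\big)+p^{-1}(\widetilde\Lambda-pB)+B+p^{-1}G .
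\]
We pair each of the four terms with $D'$:
\begin{align*}
|\langle p^{-1}\PO(D)-D,D'\rangle|&\le26\cdot13\,\eta\rho^2\le\rho^2/64,\\
p^{-1}|\langle\widetilde\Lambda-pB,D'\rangle|&\le Cp^{-1}\sqrt{1+s}\,\tau\,\|D'\|_*\le Cc_1\rho^2,\\
|\langle B,D'\rangle|&\le\beta\|D'\|_\F+\beta r^{-1/2}\|D'\|_*\le21\rho^2/C_\star,\\
p^{-1}|\langle G,D'\rangle|&\le p^{-1}\cdot3\sqrt{2p}\,\rho\cdot39\sqrt{3k\nu}\,\rho\le C\sqrt{c_0}\,\rho^2 .
\end{align*}
In the third line we split $B$ into its best rank-$r$ approximation and a remainder of spectral norm at most $\beta/\sqrt r$. In the fourth we used \eqref{eq:thin}. The constants $C$ do not depend on $c_0$, $c_1$ or $C_\star$. Choose $c_1$ small, then $C_\star$ large and $c_0$ small, so that the earlier requirements hold and each line is at most $\rho^2/64$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
\emph{Initialization.} We claim that $\|\Ms\|_\F\le\max\{\rho_0,\rho_\star\}$. Let $\rho=\|\Ms\|_\F$, and note that $\Ms\in\rho\,\cD$. If $\rho>\rho_\star$, apply Lemma~\ref{lem:step} with $Z=0$ and $D'=\Ms$. This gives
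\[
\tfrac{15}{16}\rho^2\le\langle W,\Ms\rangle\le p^{-1}\|\PO(M)\|_\F\,\rho=\rho_0\rho/2,
\]
so $\rho\le\rho_0$.

\emph{Above the noise level.} Let $T\le\infty$ be the first $t$ with $\rho_t\le\rho_\star$, and suppose that $T\ge1$. We prove by induction that, for all finite $t\le T$,
\begin{equation}\label{eq:ind}
\|Z^t-\Ms\|_\F\le\rho_t,\qquad Z^t-\Ms\in26\rho_t\,\cD .
\end{equation}
The case $t=0$ follows from the claim. Whenever \eqref{eq:ind} holds, the inequality $\|L^t-Z^t\|_\F\le\|\Ms-Z^t\|_\F$ gives
\begin{equation}\label{eq:L}
\|L^t-\Ms\|_\F\le2\rho_t .
\end{equation}
Assume \eqref{eq:ind} for some $t<T$. By Lemma~\ref{lem:geometry}, $\Ms\in\cK_t$, and $D'=Z^{t+1}-\Ms$ is admissible in Lemma~\ref{lem:step} with $\rho=\rho_t$. Compare $Z^{t+1}$ with $\Ms$ in \eqref{eq:proj} and expand the squares:
\[
\|D'\|_\F^2\le2\langle W^t-\Ms,D'\rangle+\rho_t^2/8\le\rho_t^2/4=\rho_{t+1}^2 .
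\]
Also $D'\in13\rho_t\,\cD=26\rho_{t+1}\,\cD$. This completes the induction.

\emph{Below the noise level.} If $T<\infty$, then $\|L^T-\Ms\|_\F\le2\rho_\star$. This follows from \eqref{eq:L} when $T\ge1$, and from the claim when $T=0$. Every step of the algorithm satisfies $\|Z^{t+1}-L^t\|_\F\le3\rho_t$. Since $L^t$ has rank at most $r$, it follows that $\|L^{t+1}-L^t\|_\F\le6\rho_t$. Hence, for $t\ge T$,
\[
\|L^t-\Ms\|_\F\le2\rho_\star+12\rho_T\le14\rho_\star .
\]
Together with \eqref{eq:L}, this proves the theorem with $C_1=14C_\star$.
\end{proof}

\section{Discussion}\label{sec:disc}

Theorem~\ref{thm:main} and Proposition~\ref{prop:lower} determine, up to constants, the sample size and the Frobenius error of incoherent matrix completion with finite-variance noise. The following questions are not settled here.
\begin{itemize}
\item \emph{Cheaper iterations.} We do not show that factorized gradient descent, or nuclear norm penalization, attains the same guarantee. Since Lemmas~\ref{lem:rip} and~\ref{lem:trim} are uniform, they are available for any method whose errors stay in a suitable multiple of $\cD$.
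\item \emph{Row-wise errors.} Under \eqref{eq:WF}, \citet{WF22} also bound the rows of the factor error. We prove no sharp row-wise or entrywise bound under \eqref{eq:sample}.
\item \emph{Noise together with outliers.} The range of $s$ in Theorem~\ref{thm:general} has the optimal order. We do not claim this for the factor $\sqrt{1+s}$ in the error.
\end{itemize}

\appendix

\section{Proofs for the projection step}

\subsection{Proof of Lemma~\ref{lem:geometry}}

Let $\Delta=\Ms-L$. It has rank at most $2r$, so $\|\Delta\|_*\le2\sqrt{2r}\,\rho$, and $\Ms$ satisfies \eqref{eq:K1}. For any vector $y$, the vector $\Ms y$ lies in the range of $\Us$. Hence $(\Ms y)_i^2\le\nu\|\Ms y\|_2^2$, that is,
\begin{equation}\label{eq:rows}
(\Ms_{i,\cdot})^\top\Ms_{i,\cdot}\preceq\nu M^{\star\top}\Ms\preceq2\nu(L^\top L+\Delta^\top\Delta).
\end{equation}
The same argument applies to columns. Thus $\Ms$ satisfies \eqref{eq:K2} with $\Gamma_1=\Delta^\top\Delta$ and $\Gamma_2=\Delta\Delta^\top$.

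Now let $Z\in\cK(L,\rho)$, with witnesses $\Gamma_1,\Gamma_2$, and let $D=Z-\Ms$. The triangle inequality gives $\|D\|_\F\le5\rho$ and $\|D\|_*\le5\sqrt{2r}\,\rho$. With $\Pi_U=I-\Us U^{\star\top}$ and $\Pi_V=I-\Vs V^{\star\top}$, write
\[
D=\Us(D^\top\Us)^\top+(\Pi_UD\Vs)V^{\star\top}+N,\qquad N=\Pi_UD\Pi_V .
\]
Both matrices in parentheses have Frobenius norm at most $5\rho$. It remains to factorize $N$.

Put $H=L^\top L+\Gamma_1$. If $zz^\top\preceq3\nu H$, then $z=H^{1/2}w$ for some $w$ with $\|w\|_2^2\le3\nu$. By \eqref{eq:K2}, we can therefore write $Z=PH^{1/2}$ with $\|P\|_{2,\infty}^2\le3\nu$. Since $\Ms\Pi_V=0$,
\[
N=Z\Pi_V-\Us U^{\star\top}D\Pi_V=\big[P,\ \Us\big]\,\big[\Pi_VH^{1/2},\ -\Pi_VD^\top\Us\big]^\top .
\]
The rows of the first factor have squared norm at most $4\nu$. The squared Frobenius norm of the second factor is at most
\[
\|\Delta\Pi_V\|_\F^2+\tr\Gamma_1+\|D\|_\F^2\le(4+9+25)\rho^2=38\rho^2 .
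\]
As $2\sqrt{38}<13$, rescaling gives $N=P_1Q_1^\top$ with $\|P_1\|_{2,\infty}\le\sqrt\nu$ and $\|Q_1\|_\F\le13\rho$. The column constraints give $N=Q_2P_2^\top$ in the same way. Hence $D\in13\rho\,\cD$.\qed

\subsection{Polynomial-time implementation}\label{app:cost}

We count arithmetic operations and eigendecompositions. Only step~2 needs comment. The proof of Theorem~\ref{thm:general} uses $Z^{t+1}\in\cK_t$ and \eqref{eq:proj} only when $\|L^t-\Ms\|_\F\le2\rho_t$. At all other steps it uses only $\|Z^{t+1}-L^t\|_\F\le3\rho_t$.

If $\rho_0=0$, all iterates vanish. Otherwise rescale so that $\rho_t=1$. The feasible triples $(Z,\Gamma_1,\Gamma_2)$ form a convex set within distance $O(1)$ of $(L^t,0,0)$. A separating hyperplane for this set can be computed from $O(n)$ eigendecompositions.

Suppose that $\Delta=\Ms-L^t$ has $\|\Delta\|_\F\le2$. Then the set contains the ball of radius $1/n$ around
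\[
\big(\Ms,\ \Delta^\top\Delta+2I/n,\ \Delta\Delta^\top+2I/n\big).
\]
Indeed, on that ball \eqref{eq:K1} holds, $\tr\Gamma_1\le7$, and $\Gamma_1\succeq\Delta^\top\Delta+I/n$. By \eqref{eq:rows} and $\nu\ge1/n$,
\[
Z_{i,\cdot}^\top Z_{i,\cdot}\preceq\tfrac32(\Ms_{i,\cdot})^\top\Ms_{i,\cdot}+3n^{-2}I\preceq3\nu\big((L^t)^\top L^t+\Gamma_1\big).
\]
The same holds for $\Gamma_2$ and the columns.

Consider a convex set in $\R^d$ that contains a ball of radius $a$ and lies in a known ball of radius $b$. In $O(d^2\log(b/(a\delta)))$ steps, the ellipsoid method finds a feasible point that minimizes a convex objective up to $\delta$ times its range \citep[Section~2.2]{Bub15}. In the original scale, all $L^t$ and $Z^t$ have Frobenius norm $O(\rho_0)$, so $\|W^t-L^t\|_\F\lesssim\rho_0/p\le n2^t\rho_t$. It is therefore enough to take $\log(1/\delta)=O(t+\log n)$.

Run the method for the resulting number of steps, and set $Z^{t+1}=L^t$ if it finds no feasible point. Iteration $t$ then has cost polynomial in $n$ and $t$, and both theorems remain valid.

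\section{Proofs for uniform sampling}

We encode each $D\in\cD$ to entrywise accuracy of order $2^{-h}\sqrt\nu$ by a word $w_h$, for every $h\ge0$. A bound $|w_h|\lesssim4^h$ on each length separately would lose a logarithm when summed over $h$. We obtain the stronger bound $\sum_h4^{-h}|w_h|\lesssim1$.

\subsection{Encoding with a potential}

\begin{lemma}\label{lem:greedy}
Let $\cC$ be a compact convex subset of a Euclidean space, and let $\cL$ be a linear map from that space to $\R^{n\times n}$. Let $\Phi$ be strictly convex and differentiable near $\cC$, with $\max_\cC\Phi-\min_\cC\Phi\le R$ and
\begin{equation}\label{eq:sc}
\Phi(z)\ge\Phi(y)+\langle\nabla\Phi(y),z-y\rangle+\|\cL(z-y)\|_\infty^2\qquad(y,z\in\cC).
\end{equation}
For every $x\in\cC$ there are finite lists $\omega_0,\omega_1,\dots$ of signed positions $(i,j,\pm1)$ with $\sum_h4^{-h}|\omega_h|\le R$ and the following property. For each $h$, the lists $\omega_0,\dots,\omega_h$ determine a point $x_h$ with $\|\cL(x-x_h)\|_\infty\le2^{-h}$, by a rule that depends only on $(\cC,\cL,\Phi)$.
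\end{lemma}

\begin{proof}
We maintain a compact convex set $\cC'\ni x$, initially $\cC$, and the unique minimizer $y$ of $\Phi$ on $\cC'$. Stage $h$ repeats the following step as long as $\|\cL(x-y)\|_\infty>2^{-h}$. Choose $(i,j)$ and a sign $\xi$ with $\xi\,\cL(x-y)_{ij}>2^{-h}$, and append $(i,j,\xi)$ to $\omega_h$. Replace $\cC'$ by
\[
\{z\in\cC':\ \xi\,\cL(z-y)_{ij}\ge2^{-h}\},
\]
which still contains $x$, and replace $y$ by the new minimizer $y'$.

Since $y$ minimized $\Phi$ on a convex set containing $y'$, we have $\langle\nabla\Phi(y),y'-y\rangle\ge0$. By \eqref{eq:sc}, $\Phi(y')\ge\Phi(y)+4^{-h}$. The total increase over all stages is at most $R$. Hence every stage ends, and $\sum_h4^{-h}|\omega_h|\le R$. Let $x_h$ be the value of $y$ at the end of stage $h$. The successive sets and minimizers can be recomputed from the lists without knowing $x$.
\end{proof}

\begin{lemma}\label{lem:code}
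There are an alphabet of at most $4n^2$ letters and a map $\Psi$ from words to matrices, depending only on $\Us$, $\Vs$ and $\nu$, with the following property. Every $D\in\cD$ has nonempty words $w_0,w_1,\dots$ such that
\[
\|\nu^{-1/2}D-\Psi(w_h)\|_\infty\le2^{1-h}\quad(h\ge0),\qquad\sum_{h\ge0}4^{-h}|w_h|\le C .
\]
\end{lemma}

\begin{proof}
Fix a representation \eqref{eq:D}.

\emph{The tangent part.} Apply Lemma~\ref{lem:greedy} to the set of pairs $(A_1,A_2)$ with $\|A_1\|_\F,\|A_2\|_\F\le1$, taking
\[
\cL(A_1,A_2)=\nu^{-1/2}(\Us A_1^\top+A_2V^{\star\top}),\qquad\Phi=2\|A_1\|_\F^2+2\|A_2\|_\F^2 .
\]
The function $\Phi$ is quadratic and $\|\cL(\cdot)\|_\infty^2\le\Phi$, so \eqref{eq:sc} holds. We may take $R=4$.

\emph{Cutting $N$ into rectangles.} Let $a_i=\|(Q_2)_{i,\cdot}\|_2$ and $b_j=\|(Q_1)_{j,\cdot}\|_2$. These numbers are at most $1$, and the two factorizations give $\nu^{-1/2}|N_{ij}|\le\min\{a_i,b_j\}$. For $l\ge-1$, put
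\[
I_l=\{i:a_i>2^{-l-1}\},\qquad J_l=\{j:b_j>2^{-l-1}\},\qquad m_l=|I_l|+|J_l| .
\]
Then $I_{-1}=J_{-1}=\emptyset$. Summing a geometric series for each index gives
\begin{equation}\label{eq:ml}
\sum_{l\ge0}4^{-l}m_l\le\frac{16}{3}\Big(\sum_ia_i^2+\sum_jb_j^2\Big)\le\frac{32}{3}.
\end{equation}
Outside $I_h\times J_h$, we have $\nu^{-1/2}|N_{ij}|\le2^{-h}$. The set $I_h\times J_h$ is the disjoint union, over $0\le l\le h$, of the two \emph{rectangles of level $l$},
\[
(I_l\setminus I_{l-1})\times J_l\qquad\text{and}\qquad I_{l-1}\times(J_l\setminus J_{l-1}).
\]
On the first rectangle $a_i\le2^{-l}$, and we use $N=Q_2P_2^\top$. On the second $b_j\le2^{-l}$, and we use $N=P_1Q_1^\top$. In either case, on the rectangle $I\times J$ in question,
\[
\nu^{-1/2}N_{ij}=2^{-l}\langle f_i,g_j\rangle\qquad\text{for some vectors with }\|f_i\|_2,\|g_j\|_2\le1 .
\]

\emph{Encoding a rectangle.} Let $\cC$ be the set of positive semidefinite matrices $H$, indexed by the disjoint union of $I$ and $J$, whose diagonal entries are at most $1$. It contains the Gram matrix of the vectors $f_i$ and $g_j$. Let $\cL(H)$ be $2^{-l}$ times the $I\times J$ block of $H$, extended by zeros. Let
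\[
\Phi(H)=-8\cdot4^{-l}\log\det(\mathrm{Id}+H).
\]
Put $K=\mathrm{Id}+H$. The second derivative of $-\log\det$ at $K$ in a symmetric direction $\Delta$ is $\|K^{-1/2}\Delta K^{-1/2}\|_\F^2$. For all indices $u,v$,
\[
|\Delta_{uv}|\le\sqrt{K_{uu}K_{vv}}\,\|K^{-1/2}\Delta K^{-1/2}\|\le2\|K^{-1/2}\Delta K^{-1/2}\|_\F .
\]
So the second derivative of $\Phi$ is at least $2\|\cL(\Delta)\|_\infty^2$ throughout $\cC$, and Taylor's theorem gives \eqref{eq:sc}. Moreover $0\le\log\det K\le\tr H\le m_l$. Lemma~\ref{lem:greedy} therefore applies with $R=8\cdot4^{-l}m_l$. The triple $(\cC,\cL,\Phi)$ depends only on $I$, $J$ and $l$. An empty rectangle is given empty lists.

\emph{The words.} The alphabet consists of the $2n^2$ signed positions, the $n$ indices and a separator. The word $w_h$ first records the lists $\omega_0,\dots,\omega_h$ of the tangent part. Then, for each $0\le l\le h$, it records $I_l$, $J_l$ and the lists $\omega_0,\dots,\omega_h$ of both rectangles of level $l$. Each set or list is followed by a separator, which takes at most $5(h+1)^2$ separators.

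The map $\Psi$ adds up the decoded matrices $\cL(x_h)$, and sends any word that cannot be decoded to $0$. In each entry, the tangent part and $N$ each contribute an error of at most $2^{-h}$, because the rectangles are disjoint. A list $\omega_l$, or a set $I_l$ or $J_l$, occurs only in words $w_h$ with $h\ge l$. Hence, by \eqref{eq:ml},
\[
\sum_h4^{-h}|w_h|\le\frac43\Big(4+17\sum_l4^{-l}m_l\Big)+5\sum_h(h+1)^24^{-h}\le C .\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rip}}

Fix $\theta\in(0,1/4]$. For a fixed set $S$ of positions, Bernstein's inequality gives, with probability at least $1-2e^{-x}$,
\[
\big||S\cap\Omega|-p|S|\big|\le\sqrt{2p|S|x}+x\le\theta p|S|+2x/\theta .
\]
There are at most $n^{4m}$ words of length $m$. Each word $w$ has at most $n^2$ nonempty level sets $S=\{(i,j):|\Psi(w)_{ij}|>u\}$. Take $x=17|w|\log n$ and apply a union bound. With probability $1-O(n^{-10})$, every level set $S$ of every nonempty word $w$ satisfies
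\begin{equation}\label{eq:level}
\big|p^{-1}|S\cap\Omega|-|S|\big|\le\theta|S|+\frac{34\,|w|\log n}{\theta p}.
\end{equation}

On this event, take $D\in\cD$, with words $w_h$ from Lemma~\ref{lem:code}. Put $\bar D=\nu^{-1/2}D$, so that $\|\bar D\|_\infty\le3$. For $u\in(0,3]$, let $h(u)\ge1$ be the least $h$ with $2^{1-h}\le\theta u$. Let $S_u=\{(i,j):|\Psi(w_{h(u)})_{ij}|>u\}$. Then
\[
\{|\bar D_{ij}|>(1+\theta)u\}\subseteq S_u\subseteq\{|\bar D_{ij}|>(1-\theta)u\}.
\]
Since $y^2=\int_0^{|y|}2u\,du$, it follows that, for every set $S'$ of positions,
\begin{equation}\label{eq:cake}
\frac{\|\cP_{S'}(\bar D)\|_\F^2}{(1+\theta)^2}\le\int_0^32u\,|S_u\cap S'|\,du\le\frac{\|\cP_{S'}(\bar D)\|_\F^2}{(1-\theta)^2}.
\end{equation}
If $h(u)=h$, then $u<2^{2-h}/\theta$. Therefore
\[
\int_0^32u\,|w_{h(u)}|\,du\le16\theta^{-2}\sum_h4^{-h}|w_h|\le C\theta^{-2}.
\]
Integrate \eqref{eq:level} for $S=S_u$ against $2u\,du$. Then apply \eqref{eq:cake}, once with $S'=\Omega$ and once with all positions, and multiply by $\nu$. Since $\|D\|_\F\le1$, we obtain
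\[
\big|p^{-1}\|\PO(D)\|_\F^2-\|D\|_\F^2\big|\le C\theta+\frac{C\nu\log n}{\theta^3p}.
\]
Take $\theta$ to be a small multiple of $\eta$. By the hypothesis on $p$, the right side is at most $\eta/2$.

Finally, let $q(D)=p^{-1}\|\PO(D)\|_\F^2-\|D\|_\F^2$. Then
\[
\langle p^{-1}\PO(D)-D,D'\rangle=q\Big(\frac{D+D'}2\Big)-q\Big(\frac{D-D'}2\Big).
\]
Both arguments lie in $\cD$, because $\cD$ is convex and symmetric.\qed

\section{Proofs for trimmed noise}

\subsection{Proof of Lemma~\ref{lem:reg}}

Fix a $1/4$-net of the unit sphere of $\R^n$ with at most $9^n$ points. The spectral norm of a matrix is at most twice the maximum of its bilinear form on this net. It is therefore enough to show that
\[
n\,|x^\top(\widetilde\Xi-\E\Xi)y|\le Cn(\sqrt m+b)
\]
for all $x,y$ in the net.

Let $u_i$ be the least power of two that is at least $\max\{1,\sqrt n|x_i|\}$. Define $v_j$ from $y$ in the same way, and put $z_{ij}=|\Xi_{ij}|u_iv_j$. Then
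\[
\sum_iu_i^2\le5n,\qquad\sum_jv_j^2\le5n,\qquad\sum_{i,j}\E z_{ij}^2\le25n .
\]
Call $(i,j)$ \emph{light} if $z_{ij}\le1$, and \emph{heavy} otherwise.

\emph{Light pairs.} Let $\zeta_{ij}=n\Xi_{ij}x_iy_j\mathbf 1\{z_{ij}\le1\}$. These variables are independent and bounded by $1$, and their variances sum to at most $n$. The variables $z_{ij}^2\mathbf 1\{z_{ij}\le1\}$ are independent, lie in $[0,1]$, and have total mean at most $25n$. By Bernstein's inequality and a union bound, with probability $1-O(e^{-n})$, all $x,y$ in the net satisfy
\[
\Big|\sum_{i,j}(\zeta_{ij}-\E\zeta_{ij})\Big|\le Cn,\qquad\sum_{\text{light}}z_{ij}^2\le Cn .
\]
The truncation changes the mean by
\[
\Big|\sum_{i,j}\E\zeta_{ij}-n\,x^\top(\E\Xi)y\Big|\le\sum_{i,j}\E\big[z_{ij}\mathbf 1\{z_{ij}>1\}\big]\le25n .
\]
Replacing $\Xi$ by $\widetilde\Xi$ changes at most $mn$ light terms, each by at most $2z_{ij}$. By Cauchy--Schwarz, the total change is at most $Cn\sqrt m$. It remains to prove that
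\begin{equation}\label{eq:heavy}
\sum_{\text{heavy}}|\widetilde\Xi_{ij}|u_iv_j\le Cbn .
\end{equation}

\emph{Reduction of heavy pairs to counting.} For every pair,
\[
|\widetilde\Xi_{ij}|u_iv_j\le b^{-1}\widetilde\Xi_{ij}^2(u_i^2+v_j^2)+b\min\{z_{ij},u_i^2,v_j^2\}.
\]
To check this, assume by symmetry that $u_i\ge v_j$. If $|\widetilde\Xi_{ij}|\ge bv_j/u_i$, the left side is at most $b^{-1}\widetilde\Xi_{ij}^2u_i^2$. Otherwise it is at most $bv_j^2$, and it is always at most $z_{ij}$.

The first terms on the right sum to at most $10bn$, by the bound on the lines of $\widetilde\Xi$. The second terms do not involve $\widetilde\Xi$. Over the heavy pairs, they sum to at most $4b\sum_{l\ge0}4^le_l$, where
\[
e_l=\#\{(i,j):\ u_i\ge2^l,\ v_j\ge2^l,\ z_{ij}\ge4^l\}.
\]
Note that $e_l=0$ when $4^l>5n$. We show that $\sum_l4^le_l\le Cn$.

\emph{Counting.} Fix $l$ and let $w=(u,v)\in\R^{2n}$. The count $e_l$ depends on $(x,y)$ only through the \emph{profile} obtained from $w$ by erasing the coordinates below $2^l$. For a fixed profile, $e_l$ is a sum of independent indicators, and $\E e_l\le25n16^{-l}$ by Markov's inequality. Hence
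\[
\E\,2^{(l+1)e_l}\le\exp(2^{l+1}\E e_l)\le\exp(50n8^{-l}).
\]
Give each profile the weight $\prod_{a:\,w_a\ge2^l}w_a^{-4}$. The weights of all profiles sum to at most
\[
\Big(1+\sum_{h\ge l}16^{-h}\Big)^{2n}\le\exp(3n16^{-l}).
\]
Apply Markov's inequality to the weighted sum of $2^{(l+1)e_l}$ over the profiles that arise from the net. With probability at least $1-n^{-11}$, all of them satisfy
\[
(l+1)e_l\log2\le53n8^{-l}+4\sum_{a:\,w_a\ge2^l}\log w_a+11\log n .
\]
Take a union bound over the $O(\log n)$ values of $l$ with $4^l\le5n$. Using $\sum_{l\le h}4^l/(l+1)\le C4^h/(h+1)$, we conclude that
\[
\sum_l4^le_l\lesssim n\sum_l2^{-l}+\sum_a\log w_a\sum_{l:\,2^l\le w_a}\frac{4^l}{l+1}+\log n\sum_{l:\,4^l\le5n}\frac{4^l}{l+1}
\lesssim n+\sum_aw_a^2\lesssim n .
\]
This proves \eqref{eq:heavy}. None of the events used depends on $\widetilde\Xi$, $m$ or $b$.\qed

\subsection{A thin set containing the large noise entries}

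\begin{lemma}\label{lem:ideal}
Let $\Xi$ be as in Lemma~\ref{lem:reg}. With probability $1-O(n^{-10})$, there is a $(40\log n)$-thin set $S_0$ with $|S_0|\le Cn$ such that every line of $\Xi-\cP_{S_0}(\Xi)$ has norm at most $2$.
\end{lemma}

\begin{proof}
For a line $\ell$, let $K_\ell$ be the least integer $K\ge1$ with
\begin{equation}\label{eq:Kl}
\sum_{(i,j)\in\ell}\min\{\Xi_{ij}^2,1/K\}\le3 .
\end{equation}
This inequality then holds for all larger $K$. The variables $\min\{K\Xi_{ij}^2,1\}$ along $\ell$ are independent, lie in $[0,1]$, and have total mean at most $K$. A Chernoff bound gives
\[
\Prob(K_\ell>K)\le e^{(e-1)K-3K}\le e^{-K}.
\]
The variables $K_\ell$ are independent across rows, and also across columns. Hence, with probability $1-O(n^{-10})$, we have $\sum_\ell K_\ell\le Cn$ and $\max_\ell K_\ell\le K_*:=\lceil11\log n\rceil$.

Let $S_0$ consist of the positions with $\Xi_{ij}^2>1/K_\ell$ for at least one of the two lines $\ell$ through $(i,j)$. By \eqref{eq:Kl}, the line $\ell$ selects at most $3K_\ell$ positions, and its unselected entries have squared norm at most $3$. This gives the bounds on $|S_0|$ and on the lines. Every position of $S_0$ has $\Xi_{ij}^2>1/K_*$. By \eqref{eq:Kl} with $K=K_*$, each line contains at most $3K_*\le40\log n$ such positions.
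\end{proof}

\subsection{Proof of Lemma~\ref{lem:trim}}

Put $\bar\sigma=\sigma\sqrt{np}\le\tau/4$. We work on the events of Lemmas~\ref{lem:reg} and~\ref{lem:ideal} for $\Xi=\PO(E)/\bar\sigma$. If $\sigma=0$, then $E=B=0$; in that case take $S_0=\emptyset$, and neither lemma is needed.

Let $S=S_0\cup\mathcal O$. This set is $k$-thin and has at most $C(1+s)n$ elements. Every line of $\Lambda-\cP_S(\Lambda)$ has norm at most $\tau/2$. Let $R=A+\Lambda$, and let $\cT\subseteq\cE$ be the sets in the definition of $\Trim_\tau(R)$. The set $\cE$ is $2k$-thin, and every line of $\cP_{\cE\setminus\cT}(R)$ has norm at most $\tau$.

\emph{Few entries are removed.} Consider a line on which $A$ has norm at most $\tau/2$. Removing the positions of $S$ leaves $R$ with norm at most $\tau$ on this line. So the line marks no more positions than it shares with $S$. There are at most $8\|A\|_\F^2/\tau^2$ other lines, and each marks at most $2k$ positions. By \eqref{eq:trimhyp},
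\begin{equation}\label{eq:T}
|\cT|\le2|S|+16k\|A\|_\F^2/\tau^2\le C(1+s)n .
\end{equation}

\emph{The decomposition.} Let $\psi_a(y)$ be the point of $[-a,a]$ nearest to $y$. Define
\[
\widetilde\Lambda_{ij}=\begin{cases}
0,&(i,j)\in\cT,\\
\Lambda_{ij},&(i,j)\notin S\cup\cT,\\
\psi_{|R_{ij}|}(\Lambda_{ij}),&(i,j)\in(S\cap\cE)\setminus\cT,\\
\psi_{\tau/(2\sqrt k)}(\Lambda_{ij}),&(i,j)\in S\setminus\cE,
\end{cases}
\]
and let $G=\Trim_\tau(R)-A-\widetilde\Lambda$.

\emph{The matrix $\widetilde\Lambda$.} On any line, the last three cases contribute norms of at most $\tau/2$, $\tau$ and $\tau/2$. So every line of $\widetilde\Lambda$ has norm at most $2\tau$. Since $\mathcal O$ is $s$-thin, Cauchy--Schwarz gives, for any vector $y$,
\[
\|\cP_{\mathcal O}(\widetilde\Lambda)y\|_2^2\le4\tau^2\sum_{(i,j)\in\mathcal O}y_j^2\le4\tau^2s\|y\|_2^2 .
\]
The matrix $\widetilde\Lambda-\cP_{\mathcal O}(\widetilde\Lambda)$ is entrywise no larger in absolute value than $\PO(E)$, and agrees with it outside $S\cup\cT$. By \eqref{eq:T}, Lemma~\ref{lem:reg} applies with $m=C(1+s)$ and $b=2\tau/\bar\sigma$. Since $\E\PO(E)=pB$,
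\[
\|\widetilde\Lambda-pB\|\le2\tau\sqrt s+C(\bar\sigma\sqrt{1+s}+\tau)\le C\sqrt{1+s}\,\tau .
\]

\emph{The matrix $G$.} It vanishes outside the $3k$-thin set $S\cup\cT$. On $\cT$, we have $G_{ij}=-A_{ij}$. On $(S\cap\cE)\setminus\cT$, we have $|G_{ij}|=(|\Lambda_{ij}|-|R_{ij}|)_+\le|A_{ij}|$.

Now let $(i,j)\in S\setminus\cE$. Suppose that it is not among the $2k$ largest entries of row $i$ of $R$. At least $k$ of those $2k$ entries lie outside $S$, so
\[
\sqrt k\,|R_{ij}|\le\tau/2+\|A_{i,\cdot}\|_2 .
\]
Otherwise the same inequality holds with column $j$ in place of row $i$. In both cases,
\[
|G_{ij}|=\Big(|\Lambda_{ij}|-\frac{\tau}{2\sqrt k}\Big)_+\le|A_{ij}|+\frac{\|A_{i,\cdot}\|_2+\|A_{\cdot,j}\|_2}{\sqrt k}.
\]
Because $S$ is $k$-thin, $\sum_{(i,j)\in S}\|A_{i,\cdot}\|_2^2/k\le\|A\|_\F^2$, and likewise for columns. The triangle inequality gives $\|G\|_\F\le3\|A\|_\F$.\qed

\section{Proofs of the remaining results}\label{app:rest}

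\subsection{Proof of Corollary~\ref{cor}}

Let $X,Y$ be the two blocks of $F=F^t$, and let $X^\star,Y^\star$ be those of $F^\star$. Both pairs are balanced: $X^\top X=Y^\top Y$ and $X^{\star\top}X^\star=Y^{\star\top}Y^\star$. Expanding the squares gives
\[
\|FF^\top-F^\star F^{\star\top}\|_\F^2=4\|L^t-\Ms\|_\F^2-2\|X^\top X^\star-Y^\top Y^\star\|_\F^2 .
\]
By \citet[Lemma~5.4]{Tu16}, any two matrices $F,F^\star$ of the same size with $r$ columns satisfy
\[
\min_{H^\top H=I_r}\|FH-F^\star\|_\F^2\le\frac{\|FF^\top-F^\star F^{\star\top}\|_\F^2}{2(\sqrt2-1)\,\sigma_r(F^\star)^2},
\]
where $\sigma_r$ denotes the $r$th singular value. Here $\sigma_r(F^\star)^2=2\sigma_{\min}$. So the right side is at most $4\|L^t-\Ms\|_\F^2/\sigma_{\min}$, and \eqref{eq:main} finishes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:lower}}

We combine Assouad's method with a block construction like that of \citet{CT10}. Let $d=\lceil n/(\mu r)\rceil\le2n/(\mu r)$, so that $rd\le n$. Let the columns of $V\in\R^{n\times r}$ be the normalized indicators of $r$ disjoint blocks of size $d$. Define $U$ in the same way with blocks of size $\lfloor n/r\rfloor$. Then $\|V\|_{2,\infty}^2\le\mu r/n$ and $\|U\|_{2,\infty}^2<2r/n\le\mu r/n$. For $\theta>0$, consider
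\[
M_\Theta=(\lambda U+\Theta)V^\top,\qquad\Theta\in\{-\theta,\theta\}^{n\times r}.
\]
As $\lambda\to\infty$, the column space of $M_\Theta$ tends to that of $U$. For large $\lambda$, all these matrices therefore have rank $r$ and are $\mu$-incoherent.

Draw $\Theta$ uniformly, and guess its signs by those of $\widehat MV-\lambda U$, breaking ties arbitrarily. If $Q$ guesses are wrong, then $\|\widehat M-M_\Theta\|_\F^2\ge\theta^2Q$. Each entry of $\Theta$ affects only $d$ entries of $M_\Theta$, all in one row.

(a) Assume $\sigma>0$ and take $\theta=\sigma/(2\sqrt p)$. Flipping one sign changes the law of the data by Kullback--Leibler divergence $2p\theta^2/\sigma^2=1/2$. By Pinsker's inequality, the total variation distance is at most $1/2$. So each guess is wrong with probability at least $1/4$, and $\E Q\ge nr/4$. Since $Q\le nr$, we get $\Prob(Q\ge nr/8)\ge1/7$. On this event the error is at least $\sigma\sqrt{nr/(32p)}$.

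(b) Take $\theta=K$. A given row has no observation in the first block with probability $(1-p)^d\ge e^{-2pd}\ge1/n$. Some row is of this kind with probability at least $1-1/e$. The corresponding sign is then independent of the data. Hence $\Prob(Q\ge1)\ge(1-1/e)/2>1/4$.\qed

\medskip
The same family shows that the range of $s$ in Theorem~\ref{thm:general} has the optimal order. Two members that differ in one sign disagree, on average, at $pd\le2np/(\mu r)$ observed positions. If $s\ge4np/(\mu r)$, then with probability at least $1/2$ the adversary can turn the noiseless data of one into those of the other.

\end{document}
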